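\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\nm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Compact operators on $H^\infty$]{Compact operators on the space of\\ bounded analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Approximable operator, approximation property, Cauchy transform, Hardy space}
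\subjclass[2020]{Primary 46B28; Secondary 30H05, 47B07}

\begin{abstract}
Lindenstrauss and Tzafriri asked whether a Banach space must have the approximation property if each compact operator on it is a norm limit of finite rank operators. The answer is shown to be negative, with $H^\infty$ of the unit disc and one of its separable subalgebras as counterexamples. The main result states that the distance from any operator on $H^\infty$ to the finite rank operators is comparable to its measure of non-compactness.
\end{abstract}

\maketitle

\section{Introduction}

The comparison of compact operators with operators of finite rank is as old as the theory of Banach spaces. An operator is called approximable if it is a norm limit of finite rank operators. Grothendieck \cite{Gr} proved that all compact operators with values in a Banach space $X$, whatever their domain, are approximable if and only if $X$ has the approximation property. This means that the identity of $X$ can be approximated by finite rank operators uniformly on each compact set. The first space without this property is due to Enflo \cite{E}.

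Grothendieck's criterion involves every possible domain. Whether the single domain $X$ suffices is Problem~1.e.9 in the 1977 monograph of Lindenstrauss and Tzafriri \cite{LT}; see also \cite{C,TW}. A compact non-approximable operator $Z\to X$ induces one on $Z\oplus X$, but gives nothing on $X$ itself. Compact non-approximable operators acting on one space are known, for instance, on certain subspaces of $\ell^p$ \cite{A} and on the spaces of Willis \cite{W}, and further examples are given in \cite{TW}. In the opposite direction, the closest result known to us concerns two different spaces. John \cite{J} proved that all compact operators from Pisier's space \cite{P} to its dual are nuclear, although both spaces fail the approximation property.

We study the problem in the algebra $H^\infty$ of bounded analytic functions in the unit disc $\D$. Approximation in this space has its own history. Bourgain and Reinov \cite{BR} showed that $H^\infty$ has the approximation property up to a logarithm, Jones \cite{Jo2} established the property for the neighbouring space $\mathrm{BMO}$, and Brudnyi \cite{Br} localized the question for $H^\infty$ to the trivial Gleason parts.

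One step of our argument resembles the method by which Gr\"ohn, Huusko and R\"atty\"a \cite[Theorem~2]{GHR} obtained bounded solutions of $f''+Af=0$. They regularize an integral operator, use the reproducing formula to write its value at $z$ as a pairing with a Cauchy transform, and then choose an economical representing measure for each $z$ separately. The point is that these measures need not depend analytically on $z$, although their Cauchy transforms do. We use a similar representation for an arbitrary operator on $H^\infty$. Compactness lets us choose measures which, up to a small error, have a common majorant. The task is then to remove the error without losing analyticity, and for this we rely on ideas of Bourgain \cite{B} and of Kislyakov and Xu~\cite{KX}.

\section{Main results}

Operators are linear and bounded. The closed unit ball of a Banach space $X$ is $B_X$, and $\FF(X)$ is the set of finite rank operators on $X$. The notation $a\lesssim b$ stands for $a\le Cb$ with an absolute constant $C$. The problem from \cite{LT} reads as follows.

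\begin{question}\label{q:LT}
Suppose that every compact operator $X\to X$ is approximable. Does $X$ have the approximation property?
\end{question}

The measure of non-compactness $\chi(T)$ of an operator $T$ on $X$ is the infimum of those $\e>0$ for which $T(B_X)$ is covered by finitely many balls of radius $\e$. It vanishes exactly when $T$ is compact, and $\chi(T)\le\dist(T,\FF(X))$ in any space. Our main result reverses this inequality in $H^\infty$.

\begin{theorem}\label{th:main}
Every operator $T:H^\infty\to H^\infty$ satisfies
\begin{equation*}
\dist\big(T,\FF(H^\infty)\big)\lesssim\chi(T).
\end{equation*}
In particular, every compact operator on $H^\infty$ is approximable.
\end{theorem}

No weak$^*$ continuity is assumed of $T$. The function theory behind Theorem~\ref{th:main} is developed in Section~\ref{sec:trunc}, and the proof is completed in Section~\ref{sec:finite}.

The usual way to approximate a compact operator is to compose it with a finite rank operator which is close to the identity on the image of the unit ball. To answer Question~\ref{q:LT} we must know that this is not always possible in $H^\infty$. Having no published result to quote, we prove the following in Sections~\ref{sec:kernel} and~\ref{sec:identity}.

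\begin{theorem}\label{th:ap}
There is a compact set $\mathcal{C}\subset H^\infty$ such that
\begin{equation*}
\sup_{f\in\mathcal{C}}\,\nm{f-Ff}_\infty\ge1,\quad F\in\FF(H^\infty).
\end{equation*}
\end{theorem}

Theorems~\ref{th:main} and~\ref{th:ap} answer Question~\ref{q:LT} in the negative. Their proofs are independent, but they exploit the same freedom: a kernel may be changed by terms which are invisible to analytic functions. In Theorem~\ref{th:main} this is done to the kernel of an operator, and in Theorem~\ref{th:ap} to the kernel of a trace.

The size of $H^\infty$ is not the reason for the phenomenon, as we show in Section~\ref{sec:separable}.

\begin{theorem}\label{th:sep}
There is a separable closed subalgebra $X$ of $H^\infty$, containing the disc algebra, such that every compact operator on $X$ is approximable while $X$ fails the approximation property.
\end{theorem}

\section{Truncation of kernels}\label{sec:trunc}

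Let $m$ and $m_2$ be the normalized Lebesgue measures on $\T=\partial\D$ and $\T^2$. Functions in $H^p$ are identified with their boundary values, and $H^p_0=zH^p$. We use \cite{G} as a reference for Hardy spaces. For $k\in L^\infty(\T^2)$, set
\begin{equation*}
T_kf(x)=\int_\T k(x,y)f(y)\,dm(y),\quad f\in H^\infty.
\end{equation*}
As an operator into $L^\infty(\T)$, this satisfies
\begin{equation}\label{eq:norm}
\nm{T_k}\le\esssup_{x\in\T}\int_\T|k(x,y)|\,dm(y).
\end{equation}
Let $\NN$ be the space of those $k\in L^\infty(\T^2)$ for which $T_k(H^\infty)\subset H^\infty$. Each $f\in H^\infty$ is the a.e.\ limit of a bounded sequence of polynomials, so $k\in\NN$ if and only if
\begin{equation}\label{eq:N}
\widehat{k}(i,j)=0\quad\text{whenever $i<0$ and $j\le0$}.
\end{equation}
If $k\in\NN$ and $g,h\in H^\infty$, then $g(x)h(y)k(x,y)$ belongs to $\NN$, being the kernel of $f\mapsto g\,T_k(hf)$.

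The first lemma truncates a kernel within $\NN$. It is a dual form of an interpolation theorem of Kislyakov and Xu \cite{KX} for Hardy spaces of the bidisc, and the proof is a variant of their cut-off argument.

\begin{lemma}\label{lem:cut}
Let $k=a+b\in\NN$, where $a,b\in L^\infty(\T^2)$, and let $\lambda>0$. Then there is $\kappa\in\NN$ such that $|\kappa|\le\lambda$ and
\begin{equation*}
\nm{k-\kappa}_1\lesssim\nm{a}_1+\lambda^{-1}\nm{b}_2^2.
\end{equation*}
\end{lemma}

\begin{proof}
Write $\delta=\nm{a}_1+\lambda^{-1}\nm{b}_2^2$. Let $P$ be the Riesz projection in the variable $x$, and set $U=Pk$, $V=k-Pk$ and $\rho=|U|+|V|$. Then $U(\cdot,y)\in H^2$ for a.e.\ $y$, and \eqref{eq:N} shows that $V(x,\cdot)\in H^2_0$ for a.e.\ $x$.

We have $\rho\le\rho_a+\rho_b$, where $\rho_g=|Pg|+|g-Pg|$. Kolmogorov's weak type inequality and Fubini's theorem give $m_2(\rho_a>t)\lesssim\nm{a}_1/t$ for $t>0$, while $\nm{\rho_b}_2\le2\nm{b}_2$. Hence
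\begin{equation}\label{eq:rho}
\int_{\T^2}\min\{\rho,\lambda\}^2\,dm_2\lesssim\lambda\delta,
\qquad m_2(\rho>t)\lesssim\frac{\delta}{t},\quad t\ge\lambda.
\end{equation}
It follows that $u=\log^+(\rho/\lambda)$ satisfies
\begin{equation*}
\nm{u}_2^2=\int_0^\infty2s\,m_2(\rho>\lambda e^s)\,ds\lesssim\delta/\lambda.
\end{equation*}
Let $u_1$ and $u_2$ be the conjugate functions of $u$ with respect to $x$ and $y$, respectively, and put $\Phi_j=\exp(-u-iu_j)$. Then $\Phi_1$ is a bounded outer function of $x$, and $\Phi_2$ is a bounded outer function of $y$. Since $|1-e^{-\zeta}|\le|\zeta|$ for $\re\zeta\ge0$,
\begin{equation}\label{eq:Phi}
\nm{1-\Phi_j}_2^2\le2\nm{u}_2^2\lesssim\delta/\lambda,\quad j=1,2.
\end{equation}

Define $\kappa=\Phi_1U+\Phi_2V$. Both summands satisfy \eqref{eq:N}, and $|\kappa|\le e^{-u}\rho\le\lambda$. Outside the set $E=\{\rho>\lambda\}$ we have
\begin{equation*}
|k-\kappa|\le\big(|1-\Phi_1|+|1-\Phi_2|\big)\min\{\rho,\lambda\},
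\end{equation*}
and the integral of the right-hand side is $\lesssim\delta$ by \eqref{eq:rho}, \eqref{eq:Phi} and the Cauchy--Schwarz inequality. Finally, \eqref{eq:rho} gives
\begin{equation*}
\int_E|k-\kappa|\,dm_2\le\nm{a}_1+\nm{b}_2\,m_2(E)^{1/2}+\lambda\,m_2(E)\lesssim\delta.\qedhere
\end{equation*}
\end{proof}

Lemma~\ref{lem:cut} controls the error on average, whereas \eqref{eq:norm} asks for control at almost every $x$. We pass from one to the other by means of weights and of Bourgain's analytic partition of unity \cite{B}; see also \cite{K}. A short construction is included. Below, a weight is a strictly positive function in $C^\infty(\T)$.

\begin{lemma}\label{lem:part}
For each weight $w$ there are $\theta_n,\tau_n\in H^\infty$, $n\in\Z$, such that on $\T$
\begin{enumerate}
\item[\rm (i)] $|\theta_n|\lesssim1$, $|\tau_n|\le1$, $\sum_n|\tau_n|\le3$ and $\sum_n\theta_n\tau_n^2=1$;
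\item[\rm (ii)] $|\tau_n|\,w\le4^n$;
\item[\rm (iii)] the function $w^*=\sum_n4^n|\tau_n|$ is bounded, and $\nm{w^*}_1\le8\nm{w}_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the function in the disc algebra for which $\re W=\sqrt{w}$ on $\T$ and $W(0)$ is real. Then $\re W>0$ in $\overline{\D}$, $w\le|W|^2$ on $\T$, and $\nm{W}_2^2\le2\nm{w}_1$. For $\re\zeta>0$, put
\begin{equation*}
\tau(\zeta)=\frac{\zeta^3}{(1+\zeta)^6},\qquad
\theta(\zeta)=\frac1c\int_1^2t^5\left(\frac{1+\zeta}{1+t\zeta}\right)^{12}dt,\qquad
c=\int_0^\infty\tau(t)^2\,\frac{dt}{t}.
\end{equation*}
Then $|\tau(\zeta)|\le\min\{|\zeta|^3,|\zeta|^{-3}\}$, and $\theta$ is bounded because $|1+\zeta|\le|1+t\zeta|$ for $t\ge1$. Moreover, $c\,\theta(\zeta)\tau(\zeta)^2=\int_1^2\tau(t\zeta)^2\,dt/t$, and therefore
\begin{equation*}
\sum_{n\in\Z}\theta(2^{-n}\zeta)\,\tau(2^{-n}\zeta)^2=\frac1c\int_0^\infty\tau(t\zeta)^2\,\frac{dt}{t}=1.
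\end{equation*}
The last identity is clear for $\zeta>0$ and extends by analyticity. Set $\theta_n=\theta(2^{-n}W)$ and $\tau_n=\tau(2^{-n}W)$. The bound for $\tau$ yields (i) and (ii), as well as
\begin{equation*}
w^*\le|W|^2\sum_{n\in\Z}\min\big\{|2^{-n}W|,\,|2^{-n}W|^{-5}\big\}\le4|W|^2.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:dom}
Let $\e,N>0$, and let $v$ be a weight with $\nm{v}_1\le N$. Suppose that $k=a+b\in\NN$, where
\begin{equation*}
\int_\T|a(x,y)|\,dm(y)\le\e,\qquad|b(x,y)|\le v(y),\quad x,y\in\T.
\end{equation*}
Then there are $\kappa\in\NN$ and $\widetilde{v}\in L^\infty(\T)$ such that
\begin{equation*}
\nm{T_k-T_\kappa}\lesssim\e,\qquad|\kappa(x,y)|\le\widetilde{v}(y)\ \text{a.e.},\qquad\nm{\widetilde{v}}_1\lesssim N^2/\e.
\end{equation*}
\end{lemma}

\begin{proof}
Let $w$ be a weight with $\nm{w}_1=1$. Lemma~\ref{lem:part} gives functions $\theta_n,\tau_n$ for $w$, which we evaluate at $x$, and functions $\vartheta_j,\sigma_j$ for $v$, which we evaluate at $y$. Apply Lemma~\ref{lem:cut} to
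\begin{equation*}
k_{n,j}=\tau_n\sigma_jk=\tau_n\sigma_ja+\tau_n\sigma_jb\in\NN
\end{equation*}
with $\lambda=4^jN/\e$. Since $|\tau_n\sigma_jb|^2\le4^j|\tau_n||\sigma_j|v$, we get $\kappa_{n,j}\in\NN$ such that $|\kappa_{n,j}|\le4^jN/\e$ and
\begin{equation*}
\nm{k_{n,j}-\kappa_{n,j}}_1\lesssim\int_{\T^2}|\tau_n(x)||\sigma_j(y)|\Big(|a(x,y)|+\frac{\e}{N}\,v(y)\Big)\,dm_2.
\end{equation*}
Summing over $j$ and integrating first in $y$, we obtain
\begin{equation}\label{eq:sumj}
\sum_j\nm{k_{n,j}-\kappa_{n,j}}_1\lesssim\e\,\nm{\tau_n}_1.
\end{equation}

Define $\kappa_w=\sum_{n,j}\theta_n\tau_n\vartheta_j\sigma_j\kappa_{n,j}$. The sum of the moduli of the terms is at most $\widetilde{v}(y)=C(N/\e)v^*(y)$, where $C$ is absolute. The function $\widetilde{v}$ is bounded, does not depend on $w$, and satisfies $\nm{\widetilde{v}}_1\lesssim N^2/\e$. By dominated convergence, $\kappa_w$ belongs to
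\begin{equation*}
\mathcal{M}=\big\{\kappa\in\NN:|\kappa(x,y)|\le\widetilde{v}(y)\ \text{a.e.}\big\}.
\end{equation*}
Denote $I(\kappa,w)=\int_{\T^2}|k-\kappa|\,w(x)\,dm_2$. As $k=\sum_{n,j}\theta_n\tau_n\vartheta_j\sigma_jk_{n,j}$, Lemma~\ref{lem:part} and \eqref{eq:sumj} imply
\begin{equation*}
I(\kappa_w,w)\lesssim\sum_{n,j}4^n\nm{k_{n,j}-\kappa_{n,j}}_1\lesssim\e\,\nm{w^*}_1\lesssim\e.
\end{equation*}

The set $\mathcal{M}$ is convex and weakly compact in $L^2(\T^2)$, and the weights of integral one form a convex set. The function $I$ is convex and weakly lower semicontinuous in $\kappa$, and affine in $w$. Under these conditions the minimax theorem \cite{F} gives
\begin{equation*}
\min_{\kappa\in\mathcal{M}}\,\sup_wI(\kappa,w)=\sup_w\,\min_{\kappa\in\mathcal{M}}I(\kappa,w)\lesssim\e.
\end{equation*}
Since $\sup_wI(\kappa,w)=\esssup_x\int_\T|k-\kappa|\,dm(y)$, an application of \eqref{eq:norm} completes the proof.
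\end{proof}

\section{Distance to finite rank operators}\label{sec:finite}

We use two standard results of Banach space theory, both of which can be found in \cite{DJT}. The first is the principle of local reflexivity. If $Z$ is a Banach space, $E\subset Z^{**}$ is a finite dimensional subspace and $\mathcal{G}\subset Z^*$ is a finite set, then there is an operator $L:E\to Z$ such that $\nm{L}\le2$, $Le=e$ for $e\in E\cap Z$, and $g(Le)=e(g)$ for $e\in E$ and $g\in\mathcal{G}$.

The second concerns absolutely summing operators, that is, operators $S$ on $X$ for which
\begin{equation*}
\sum_l\nm{Sf_l}\le M\sup_{\xi\in B_{X^*}}\sum_l|\xi(f_l)|
\end{equation*}
holds with a fixed $M$ for all finite families $\{f_l\}\subset X$. By Pietsch's theorem, such an operator factors through a Hilbert space.

The ball $B_{X^*}$ always carries the weak$^*$ topology. Let $T$ be an operator on $X$ and $\e>\chi(T)$. If $g_1,\dotsc,g_r$ is an $\e$-net for $T(B_X)$, then
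\begin{equation*}
\nm{T^*\xi-T^*\eta}\le2\e+\max_l|(\xi-\eta)(g_l)|,\quad\xi,\eta\in B_{X^*}.
\end{equation*}
By compactness, there are an open cover $O_1,\dotsc,O_p$ of $B_{X^*}$ and functionals $\lambda_1,\dotsc,\lambda_p\in T^*(B_{X^*})$ such that
\begin{equation}\label{eq:net}
\nm{T^*\xi-\lambda_i}<3\e,\quad\xi\in O_i.
\end{equation}

The next lemma shows that it suffices to approximate $T$ by operators which factor through a Hilbert space. These need not be compact.

\begin{lemma}\label{lem:hilbert}
Let $T$ and $S$ be operators on a Banach space $X$. If $S$ factors through a Hilbert space, then $\dist(T,\FF(X))\le\nm{T-S}+6\chi(T)$.
\end{lemma}

\begin{proof}
Let $\e>\chi(T)$. By \eqref{eq:net} and a partition of unity, there is a map $\Xi:B_{X^*}\to X^*$, continuous into the norm topology, such that $\nm{\Xi(\xi)-T^*\xi}\le3\e$ for all $\xi$. For $F\in\FF(X)$, the function $\phi_F(\xi)=\nm{\Xi(\xi)-F^*\xi}$ is continuous on $B_{X^*}$. Put $d=\inf_F\max\phi_F$, so that $\dist(T,\FF(X))\le d+3\e$.

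The real continuous functions which majorize some $\phi_F$ form a convex set, and this set does not meet the open convex set $\{\phi:\max\phi<d\}$. A separating functional is positive, since the first set is stable under addition of non-negative functions. Thus there is a regular probability measure $\nu$ on $B_{X^*}$ such that
\begin{equation}\label{eq:nu}
\int\phi_F\,d\nu\ge d,\quad F\in\FF(X).
\end{equation}

Write $S=BA$, where $A:X\to H$, $B:H\to X$ and $H$ is a Hilbert space with an orthonormal basis $\{e_i\}$. Since $\sum_i|\xi(Be_i)|^2\le\nm{B}^2$ on $B_{X^*}$, the integral $\int|\xi(Be_i)|^2\,d\nu(\xi)$ is non-zero for at most countably many indices $i_1,i_2,\dotsc$. For any other index, the continuous function $\xi\mapsto\xi(Be_i)$ vanishes on the support of $\nu$. Let $P_n$ be the orthogonal projection onto the span of $\{e_{i_l}:l\le n\}$, and let $F_n=BP_nA$. On the support of $\nu$,
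\begin{equation*}
\phi_{F_n}(\xi)\le3\e+\nm{T-S}+\nm{A}\bigg(\sum_{l>n}|\xi(Be_{i_l})|^2\bigg)^{1/2}.
\end{equation*}
Dominated convergence and \eqref{eq:nu} give $d\le3\e+\nm{T-S}$. Now let $\e\to\chi(T)$.
\end{proof}

Recall that $H^\infty$ is the dual of $L^1/H^1_0$ under the pairing $\langle f,g\rangle=\int_\T fg\,dm$. Up to complex conjugation, $L^1/H^1_0$ is the space of Cauchy transforms of absolutely continuous measures, and selecting a function from a coset amounts to selecting a representing measure.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $X=H^\infty$ and $\e>\chi(T)$. Fix $\lambda_1,\dotsc,\lambda_p$ as in \eqref{eq:net}, and put $N=p(2\nm{T}+1)+1$. We first regularize $T$, then truncate the resulting kernels, and finally pass to the limit.

Let $\alpha=(\mathcal{G},n)$, where $\mathcal{G}\subset H^\infty$ is finite and $n\ge1$. For $x\in\T$, let $\mu_x(f)$ be the value at $x$ of the $n$th Fej\'er mean of $Tf$. Then $\mu_x\in T^*(B_{X^*})$, and $\mu_x=\sum_{j=0}^nx^j\nu_j$ for some $\nu_j\in X^*$. Apply local reflexivity to $Z=L^1/H^1_0$, to the span $E$ of all $\nu_j$ and $\lambda_i$, and to $\mathcal{G}$. Fej\'er means act on $Z$ as contractions and converge strongly to the identity. After composing with one of high order, we get an operator $L:E\to Z$ such that $\nm{L}\le2$, every coset in $L(E)$ contains a trigonometric polynomial, and
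\begin{equation}\label{eq:L}
|\langle f,L\mu_x\rangle-\mu_x(f)|\le1/n,\quad f\in\mathcal{G},\quad x\in\T.
\end{equation}

Since polynomials are dense in $H^1_0$, the norm of a coset in $L(E)$ is the infimum of the $L^1$-norms of the trigonometric polynomials in it. Choose trigonometric polynomials $b_i\in L\lambda_i$ and $c_j\in L\nu_j$ with $\nm{b_i}_1\le2\nm{T}+1$, and set $c(x,y)=\sum_{j=0}^nx^jc_j(y)$. By \eqref{eq:net}, for each $x\in\T$ there are an index $i(x)$ and a polynomial $h_x\in H^1_0$ such that
\begin{equation}\label{eq:rep}
\int_\T\big|c(x,y)-h_x(y)-b_{i(x)}(y)\big|\,dm(y)<6\e.
\end{equation}
A choice which works at one point works in a neighbourhood of it. We may therefore assume that $i(x)$ and $h_x$ are constant on each set of a finite Borel partition of $\T$.

Put $k_\alpha(x,y)=c(x,y)-h_x(y)$. For $f\in H^\infty$, the function $T_{k_\alpha}f(x)=\langle f,L\mu_x\rangle$ is a polynomial in $x$, and hence $k_\alpha\in\NN$. Direct the indices $\alpha$ by increasing $\mathcal{G}$ and $n$. Then \eqref{eq:L} and the maximum principle imply
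\begin{equation}\label{eq:conv}
\lim_\alpha T_{k_\alpha}f(z)=Tf(z),\quad f\in H^\infty,\quad z\in\D.
\end{equation}

Choose a weight $v\ge\sum_i|b_i|$ with $\nm{v}_1\le N$. By \eqref{eq:rep}, Lemma~\ref{lem:dom} applies to $k_\alpha$, with $b(x,y)=b_{i(x)}(y)$ and with $6\e$ in place of $\e$. It provides an operator $S_\alpha$ on $H^\infty$ such that
\begin{equation*}
\nm{T_{k_\alpha}-S_\alpha}\lesssim\e,\qquad
\nm{S_\alpha f}_\infty\le\int_\T|f|\,\widetilde{v}_\alpha\,dm,\qquad\nm{\widetilde{v}_\alpha}_1\le M,
\end{equation*}
where $M=CN^2/\e$ does not depend on $\alpha$.

Define $Sf(z)$ as the limit of $S_\alpha f(z)$ along an ultrafilter which contains all tails of the index set. By Montel's theorem, $S$ is an operator on $H^\infty$, and \eqref{eq:conv} gives $\nm{T-S}\lesssim\e$. For $f_1,\dotsc,f_r\in H^\infty$ and $z_1,\dotsc,z_r\in\D$, we have
\begin{equation*}
\sum_{l=1}^r|Sf_l(z_l)|\le M\,\bigg\lVert\sum_{l=1}^r|f_l|\bigg\rVert_{L^\infty(\T)}\le M\sup_{z\in\D}\,\sum_{l=1}^r|f_l(z)|.
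\end{equation*}
Thus $S$ is absolutely summing and factors through a Hilbert space. Lemma~\ref{lem:hilbert} yields $\dist(T,\FF(H^\infty))\lesssim\e$, and it remains to let $\e\to\chi(T)$.
\end{proof}

\section{A kernel on products of circles}\label{sec:kernel}

Theorem~\ref{th:ap} rests on the trace method of Enflo \cite{E}. In this section we construct the kernel of the trace. The labels used below form a hash tree in the sense of Merkle \cite{M}. They are modelled on the non-standard filtrations of Vershik \cite{V}, for which Tsirelson gave an example based on polynomials over finite fields; see \cite{CL}. Damping a sum by analytic factors is a device familiar from the work of Jones \cite{Jo1}.

Consider finite words $s$ in the letters $0$ and $1$, the empty word included. The length of $s$ is $|s|$, its children are $s0$ and $s1$, and $s$ counts as a prefix of itself. Write $s\prec t$ if $t$ is a proper prefix of $s$, or if there is a word $r$ such that $s$ begins with $r0$ and $t$ begins with $r1$. This is a total order, in which each word comes after its descendants.

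For $D\ge0$, let $\Omega_D$ be the torus of points $\om=(z_s)_{|s|\le D}$, $z_s\in\T$, with the Haar probability measure $m_D$. Its characters are indexed by families of integers $\alpha=(\alpha_s)_{|s|\le D}$. Let $\Lambda_D$ consist of those $\alpha\ne0$ whose last non-zero entry, with respect to $\prec$, is positive. We shall use the following consequence of Fubini's theorem.
\begin{itemize}
\item[$(*)$] Suppose that a bounded Borel function on $\Omega_D$ depends only on the coordinates $z_s$ with $s\preceq t$, and belongs to $H^\infty_0$ as a function of $z_t$. Then its Fourier spectrum lies in $\Lambda_D$.
\end{itemize}
Let $\Omega$ be the disjoint union of all $\Omega_D$. Denote by $\HH$ the space of bounded functions on $\Omega$ whose restriction to each $\Omega_D$ is a Borel function with spectrum in $\Lambda_D$. It is a Banach space under the supremum norm.

\begin{lemma}\label{lem:kernel}
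There is a function $K$ on $\Omega\times\Omega$, with $K(\om,\om)=1$ for all $\om$, whose sections $K_\om=K(\om,\cdot)$ have the following properties.
\begin{enumerate}
\item[\rm (i)] $\{K_\om:\om\in\Omega\}$ is a relatively compact subset of $\HH$.
\item[\rm (ii)] Each $\Omega_D$ splits into finitely many products of arcs, called boxes, such that the map $\om\mapsto K_\om\in\HH$ and all the functions $K_\om$ are continuous on each box.
\item[\rm (iii)] If $g$ is a trigonometric polynomial on $\Omega_D$ with spectrum in $\Lambda_D\cup\{0\}$, then
\begin{equation*}
\bigg|\int_{\Omega_D}K(\om,\om')g(\om)\,dm_D(\om)\bigg|\le2^{-D/2}\nm{g}_\infty,\quad\om'\in\Omega.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Labels.} Let $\F_d$ be the field with $q_d=4^{d+5}$ elements. Split $\T$ into $q_d$ half-open arcs $I_{d,j}$ of equal length, indexed by $j\in\F_d$. Put $Q_d=\F_d^2\cup\{\star\}$, where $\star$ is an extra symbol. Since $(16q_d^2+1)^2\le q_d^5$, we can assign to the pairs $(\beta,\gamma)\in Q_{d+1}^2$ distinct polynomials $p^d_{\beta,\gamma}$ over $\F_d$ of degree at most four.

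For $\om\in\Omega_D$, define labels $\ell_s(\om)\in Q_{|s|}$ recursively. Set $\ell_s=\star$ if $|s|=D+1$, and
\begin{equation*}
\ell_s=\big(j,\,p^d_{\ell_{s0},\ell_{s1}}(j)\big)\quad\text{if $|s|=d\le D$ and $z_s\in I_{d,j}$}.
\end{equation*}
The label $\ell_s$ depends only on the coordinates of $s$ and its descendants. All labels are constant on each box $\prod_sI_{|s|,j_s}$.

Let $\om=(z_s)\in\Omega_D$, $\om'=(z'_s)\in\Omega_E$ and $n=\min\{D,E\}$. We say that a word $s$ with $|s|\le n+1$ \emph{agrees} if $\ell_s(\om)=\ell_s(\om')$. A word of length at most $n$ is a \emph{collision} if it agrees but at least one of its children does not.

\emph{Damping factors.} For each $Z\subset\F_d$ with at most four elements, the set $\Gamma=\bigcup_{j\in Z}\{zz':z,z'\in I_{d,j}\}$ is a finite union of arcs with $m(\Gamma)\le8/q_d$. Choose a smooth function $\eta:\T\to[0,1]$ such that $\eta=1$ on $\Gamma$ and $\widehat{\eta}(0)\le9/q_d$. With $\widetilde{\eta}$ the conjugate function, put $\psi_{d,Z}=\exp(\widehat{\eta}(0)-\eta-i\widetilde{\eta})$. This function belongs to the disc algebra, and $\psi_{d,Z}(0)=1$.

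Let $|s|=d\le n$. If both children of $s$ agree, set $\Psi_s=1$. Otherwise $\om$ and $\om'$ use different polynomials at $s$. These coincide on a set $Z$ of at most four points, and we set $\Psi_s=\psi_{d,Z}(z_sz'_s)$. In all cases $|\Psi_s|\le\exp(9/q_d)$. If $s$ is a collision, then $z_s,z'_s\in I_{d,j}$ for some $j\in Z$, and so $|\Psi_s|\le\exp(9/q_d-1)$. As $\sum_d9\cdot2^d/q_d<1$, any set $\Sigma$ of words of length at most $n$ satisfies
\begin{equation}\label{eq:damp}
\prod_{t\in\Sigma}|\Psi_t|\le e^{1-c(\Sigma)},
\end{equation}
where $c(\Sigma)$ is the number of collisions in $\Sigma$.

\emph{The kernel.} For $|s|\le n$, let $A(s)$ consist of $s0$, $s1$ and all words $r0$ such that $r1$ is a prefix of $s$. Every word in $A(s)$ precedes $s$. Put $e_s=\overline{z_s}z'_s$ if all words in $A(s)$ agree, and $e_s=0$ otherwise. Define $u_d=2^{-d}\sum_{|s|=d}e_s$ for $d\le n$. For $|s|=d<n$, set
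\begin{equation*}
v_s=\frac{e_{s0}+e_{s1}}{2}-e_s,\qquad
G_d=2^{-d}\sum_{|s|=d}v_s\prod_{t\succ s,\ |t|\le d+1}\Psi_t.
\end{equation*}
Let $G_d=0$ for $d\ge n$, and finally $K=u_0+\sum_{d\ge0}G_d$. If $\om=\om'$, then every $e_s$ equals one, and hence $K=1$.

We claim that
\begin{equation}\label{eq:Gd}
|G_d|\lesssim2^{-d}.
\end{equation}
Let $|s|=d<n$ and $v_s\ne0$. Then $r0$ agrees whenever $r1$ is a prefix of $s$, since such a word $r0$ belongs to each of $A(s)$, $A(s0)$ and $A(s1)$. Suppose first that $s$, its children and its grandchildren all agree. Then for $t=s,s0,s1$ we have $e_t=\overline{z_t}z'_t$ and $|e_t-1|\le2\pi/q_d$, so that $|v_s|\le4\pi/q_d$. By \eqref{eq:damp}, these words contribute at most $4\pi e\,2^d/q_d<1$ to $2^d|G_d|$.

Let $s_1\prec\dots\prec s_N$ be the remaining words of length $d$ with $v_s\ne0$. Fix $i<N$, and let $r$ be the longest common prefix of $s_i$ and $s_{i+1}$. Then $s_i$ begins with $r0$ and $s_{i+1}$ begins with $r1$, so $r0$ agrees. On the other hand, $s_i$ or one of its children or grandchildren does not agree. The path from $r0$ down to this word contains a collision $t_i$. The word $t_i$ begins with $r0$, and it is a prefix or a child of $s_i$.

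If $t_i$ is a prefix or a child of a word of length $d$, then that word begins with $r0$ and precedes $s_{i+1}$. Therefore $t_i\ne t_l$ for $i<l<N$. Moreover, $t_l\succ s_i$ for $i<l<N$, since $t_l$ is a prefix or a child of $s_l$. The product attached to $s_i$ thus runs over at least $N-1-i$ collisions. Since $|v_s|\le2$, the contribution of $s_1,\dotsc,s_N$ to $2^d|G_d|$ is at most $2\sum_{i=1}^Ne^{2-N+i}\lesssim1$ by \eqref{eq:damp}. This proves \eqref{eq:Gd}.

\emph{Analyticity.} Since $u_{d+1}-u_d=2^{-d}\sum_{|s|=d}v_s$, we have
\begin{equation*}
K-u_n=\sum_{d<n}2^{-d}\sum_{|s|=d}\ \sum_{t\succ s,\ |t|\le d+1}
\bigg(v_s\prod_{s\prec r\prec t,\ |r|\le d+1}\Psi_r\bigg)(\Psi_t-1).
\end{equation*}
The factor in large parentheses depends only on the coordinates of $\om$ and $\om'$ which precede $t$. When these are fixed, $\Psi_t-1$ is an $H^\infty_0$ function of $z_tz'_t$. By $(*)$, the function $K-u_n$ has spectrum in $\Lambda_D$ for each fixed $\om'$, and in $\Lambda_E$ for each fixed $\om$. Each $e_s$ also satisfies the hypothesis of $(*)$ as a function of $\om'$. Together with \eqref{eq:Gd}, this gives $K_\om\in\HH$.

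It also follows that $K$ may be replaced by $u_n$ in the integral in (iii). If $D\ne E$, then no word of length $n+1$ agrees, because exactly one of its two labels is $\star$. In this case $u_n=0$. If $D=E$, then the functions $e_s(\cdot,\om')$, $|s|=D$, are bounded by one, and they are pairwise orthogonal, as is seen by integrating first in the later coordinate. Hence $\nm{u_D(\cdot,\om')}_2\le2^{-D/2}$, and (iii) follows.

\emph{Compactness.} On the set where $D,E>d$, the function $G_d$ is one of finitely many continuous functions of $(z_s,z'_s)_{|s|\le d+1}$. Which one it is depends only on the labels $\ell_s(\om)$ and $\ell_s(\om')$ with $|s|\le d+2$, and these range over finite sets independent of $D$ and $E$. Elsewhere $G_d=0$. By uniform continuity, $\{G_d(\om,\cdot):\om\in\Omega\}$ is totally bounded in the supremum norm, and $G_d$ has the continuity properties in (ii). The same applies to $u_0$. The series defining $K$ converges uniformly by \eqref{eq:Gd}, which gives (i) and (ii).
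\end{proof}

\section{Approximation of the identity}\label{sec:identity}

We transfer Lemma~\ref{lem:kernel} to the disc. Each torus is placed on $\T$ by the classical lacunary substitution, and different tori are kept apart by automorphisms of $\D$.

\begin{proof}[Proof of Theorem~\ref{th:ap}]
Let $\Pi_D$ be the product of Fej\'er kernels of degree $M=M_D\ge1$ in all coordinates of $\Omega_D$. Almost every $\om\in\Omega_D$ is an interior point of its box. At such a point $K_\om$ is continuous and equals one. By dominated convergence, we may take $M_D$ so large that
\begin{equation}\label{eq:fejer}
\bigg|\int_{\Omega_D}(\Pi_D*\Pi_D*K_\om)(\om)\,dm_D(\om)-1\bigg|\le2^{-D}.
\end{equation}

Put $n_s=(4M)^i$ if $s$ is the $i$th word of length at most $D$ in the order $\prec$. If $\alpha\ne0$ and all $|\alpha_s|\le2M$, then $\alpha\cdot n=\sum_s\alpha_sn_s$ is non-zero and has the sign of the last non-zero entry of $\alpha$. In particular, on the spectrum of $\Pi_D$ the map $\alpha\mapsto\alpha\cdot n$ is injective, and it is positive exactly for $\alpha\in\Lambda_D$. Let $\gamma_D(\zeta)=(\zeta^{n_s})_{|s|\le D}$. For $g\in\HH$ and $f\in L^\infty(\T)$, define
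\begin{align*}
J_Dg(\zeta)&=(\Pi_D*g)(\gamma_D(\zeta)),\quad\zeta\in\T,\\
R_Df(\om)&=\int_\T\Pi_D\big(\om\,\overline{\gamma_D(\zeta)}\big)f(\zeta)\,dm(\zeta)
=\sum_\alpha\widehat{\Pi}_D(\alpha)\widehat{f}(\alpha\cdot n)\,\om^\alpha,\quad\om\in\Omega_D.
\end{align*}
Then $J_Dg$ is an analytic polynomial with $\nm{J_Dg}_\infty\le\nm{g}_{\HH}$. The operator $R_D$ is positive and fixes constants, so it is a contraction, and it preserves integrals. If $f\in H^\infty$, then the spectrum of $R_Df$ lies in $\Lambda_D\cup\{0\}$. Moreover,
\begin{equation}\label{eq:RJ}
R_DJ_Dg=\Pi_D*\Pi_D*g.
\end{equation}

Let $W(z)=(1+z)/(1-z)$, $t_D=4^{D^2}$ and
\begin{equation*}
h_D=\frac{W}{W+t_D}\cdot\frac{t_{D+1}}{W+t_{D+1}}.
\end{equation*}
Since $\re W\ge0$, we have $|h_D|\le\min\{1,|W|/t_D,t_{D+1}/|W|\}$. Thus $\sum_D|h_D|\le4$, and the series converges locally uniformly on $\overline{\D}\setminus\{1\}$. Let $\vp_D$ be the automorphism of $\D$ for which $W\circ\vp_D=\sqrt{t_Dt_{D+1}}\,W$. On $\T\setminus\{\pm1\}$ we have $h_D\circ\vp_D\to1$ and
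\begin{equation*}
\sum_{E\ne D}|h_E\circ\vp_D|\le2\big(|W|+|W|^{-1}\big)\sqrt{t_D/t_{D+1}}\to0,\quad D\to\infty.
\end{equation*}
By dominated convergence, the functions $r_D=|1-h_D\circ\vp_D|+\sum_{E\ne D}|h_E\circ\vp_D|$ tend to zero in $L^1(\T)$.

The formula
\begin{equation*}
Jg=\sum_{E\ge0}h_E\cdot\big((J_Eg)\circ\vp_E^{-1}\big)
\end{equation*}
defines an operator $J:\HH\to H^\infty$ with $\nm{J}\le4$, and
\begin{equation}\label{eq:glue}
|(Jg)\circ\vp_D-J_Dg|\le r_D\,\nm{g}_{\HH}\quad\text{a.e.\ on $\T$}.
\end{equation}
Put $f_\om=JK_\om$. By Lemma~\ref{lem:kernel}(i), the closure $\mathcal{C}$ of $\{f_\om:\om\in\Omega\}$ is compact. For an operator $T$ on $H^\infty$, define
\begin{equation*}
\beta_D(T)=\int_{\Omega_D}R_D\big((Tf_\om)\circ\vp_D\big)(\om)\,dm_D(\om).
\end{equation*}
The integrand is measurable by Lemma~\ref{lem:kernel}(ii), and
\begin{equation}\label{eq:beta}
|\beta_D(T)|\le\sup_{f\in\mathcal{C}}\,\nm{Tf}_\infty.
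\end{equation}

For the identity operator $\mathrm{Id}$, the relations \eqref{eq:fejer}, \eqref{eq:RJ} and \eqref{eq:glue} give
\begin{equation*}
|\beta_D(\mathrm{Id})-1|\le2^{-D}+\nm{r_D}_1\sup|K|\to0,\quad D\to\infty.
\end{equation*}
Next, let $Ff=\lambda(f)g$, where $\lambda\in(H^\infty)^*$ and $g\in H^\infty$, and write $g_D=R_D(g\circ\vp_D)$. Then
\begin{equation*}
\beta_D(F)=(\lambda\circ J)\bigg(\int_{\Omega_D}g_D(\om)K_\om\,dm_D(\om)\bigg),
\end{equation*}
with a Bochner integral in $\HH$. Lemma~\ref{lem:kernel}(iii) shows that $|\beta_D(F)|\le4\cdot2^{-D/2}\nm{\lambda}\nm{g}_\infty$. By linearity, $\beta_D(\mathrm{Id}-F)\to1$ for every $F\in\FF(H^\infty)$. The theorem now follows from \eqref{eq:beta}.
\end{proof}

\section{Separable algebras}\label{sec:separable}

Let $X$ be a closed subspace of a Banach space $Y$. An extension operator for $X$ is a linear contraction $\mathcal{E}:X^*\to Y^*$ such that $(\mathcal{E}\xi)|_X=\xi$ for all $\xi\in X^*$. By a theorem of Heinrich and Mankiewicz \cite{HM}, every separable subspace of $Y$ is contained in a separable closed subspace which has an extension operator; see also \cite{SY}.

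\begin{proof}[Proof of Theorem~\ref{th:sep}]
Choose separable closed subspaces $X_1\subset X_2\subset\dotsb$ of $H^\infty$, with extension operators $\mathcal{E}_n$, such that $X_1$ contains the disc algebra and the set $\mathcal{C}$ of Theorem~\ref{th:ap}, and $X_{n+1}$ contains all products of two elements of $X_n$. The closure $X$ of their union is a separable algebra. Let $\mathcal{E}\xi$ be the weak$^*$ limit of $\mathcal{E}_n(\xi|_{X_n})$ along a fixed free ultrafilter. Then $\mathcal{E}$ is an extension operator for $X$.

By the Hahn--Banach theorem, each finite rank operator on $X$ extends to a finite rank operator on $H^\infty$. Since $\mathcal{C}\subset X$, Theorem~\ref{th:ap} shows that $X$ fails the approximation property.

Let $T:X\to X$ be compact and $\e>0$. The restriction of $\mathcal{E}^*$ to $H^\infty$ is a contraction $Q:H^\infty\to X^{**}$ which is the identity on $X$. As $T^{**}$ is compact and takes values in $X$, the operator $T^{**}Q$ is a compact operator on $H^\infty$ extending $T$. By Theorem~\ref{th:main}, there is $F\in\FF(H^\infty)$ with $\nm{T^{**}Q-F}<\e$. Consequently,
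\begin{equation*}
\nm{Tf-QFf}=\nm{Q(Tf-Ff)}\le\e,\quad f\in B_X.
\end{equation*}
Let $g_1,\dotsc,g_r\in X$ be an $\e$-net for $T(B_X)$, and let $E\subset X^{**}$ be spanned by these functions and by $QF(X)$. Local reflexivity gives $L:E\to X$ with $\nm{L}\le2$ and $Lg_i=g_i$ for all $i$. If $f\in B_X$ and $\nm{Tf-g_i}\le\e$, then
\begin{equation*}
\nm{Tf-LQFf}\le\nm{Tf-g_i}+\nm{L(g_i-QFf)}\le5\e.
\end{equation*}
Since $LQF|_X\in\FF(X)$, the operator $T$ is approximable.
\end{proof}

\begin{remark}
Question~\ref{q:LT} has a negative answer over the real scalars as well. A real-linear operator $T$ on $H^\infty$ is the sum of its complex-linear part $f\mapsto(Tf-iT(if))/2$ and a conjugate-linear part. The latter becomes complex-linear when composed with the isometry $f(z)\mapsto\overline{f(\overline{z})}$. Theorem~\ref{th:main} therefore shows that compact real-linear operators are approximable. If a real-linear operator of finite rank were close to the identity on $\mathcal{C}\cup i\mathcal{C}$, then its complex-linear part would contradict Theorem~\ref{th:ap}.
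\end{remark}

\end{document}
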